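\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Lin}{\mathcal L}
\newcommand{\id}{\mathrm{id}}
\newcommand{\kk}{\mathfrak k}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\subset}{\subseteq}
\renewcommand{\supset}{\supseteq}

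\begin{document}
\title{Orthogonal quantum groups generated by reflections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20G42 (Primary); 18M30, 46L37, 20F55 (Secondary)}
\keywords{compact quantum group, reflection, non-easy quantum group, planar algebra}

\begin{abstract}
We prove a quantum analogue of the classification of real reflection groups in large dimension. Let $G\subset O_N^+$ be irreducible, generated by reflections and not monomial. If $N$ is large, then $G$ is $O_N^+$, or a cocycle twist of $S_{N+1}^+$ or $S_{N+1}$, or its projective version is a cocycle twist of $PO_N$, $PSO_N$, $PSp_N$ or $PU_N$. We assume neither that $G$ contains the permutation matrices nor that its relations have bounded degree. The proof also shows that $S_N\subset S_N^+$ and $O_N^*\subset O_N^+$ are maximal for large $N$.
\end{abstract}

\maketitle

\section*{Introduction}

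A \emph{reflection} of a compact quantum group $G\subset O_N^+$ is a classical point of $G$ which acts on $\R^N$ as the reflection in a hyperplane. The quantum groups attached to linear categories of partitions contain $S_N$, so they all have reflections.

Among these, the easy quantum groups of Banica and Speicher \cite{BS09} have been classified \cite{RW16}. Non-easy examples were found by Gromada and Weber \cite{GW19,GW20} through a computer search among generators on at most four points, and by Maassen \cite{Maa20}. Maassen's examples are monomial. Those of Gromada and Weber could all be traced back to easy ones, by operations such as passing to a subrepresentation or twisting by a cocycle. It is natural to ask whether longer generators hide quantum groups of an entirely different kind.

We show that they do not, as long as $N$ is large and the quantum group is irreducible, non-monomial and generated by reflections. Partitions play no role in the argument: the relevant structure is already forced by the reflections. The outcome is stated in Theorem~\ref{T.main} and summarized in Table~\ref{t.list}.

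\begin{table}[ht]
\small
\begin{tabular}{llll}
\hline
Twist of & Summands of $V\otimes V$ & Example in \cite{GW19} & Section\\
\hline
$S_{N+1}^+$ & $1,\ N,\ N^2$ & $\mathcal V$ applied to the three-block & \ref{secc.freeperm}\\
$S_{N+1}$ & $1,\ N,\ N^2/2,\ N^2/2$ & & \ref{secc.sym}\\
$O_N^+$ & $1,\ N^2$ & non-crossing pairings & \ref{secc.first}\\
$PU_N$ & $1,\ N^2$ & twisted half-liberation & \ref{secc.skein}, \ref{secc.last}\\
$PO_N,PSO_N,PSp_N$ & $1,\ N^2/2,\ N^2/2$ & twisted crossings & \ref{secc.skein}, \ref{secc.last}\\
\hline
\end{tabular}
\medskip
\caption{The non-monomial cases. Here $V=\C^N$, and dimensions are given to leading order.}
\label{t.list}
\end{table}

The proof has three parts. In Section~\ref{sec.pos}, a positivity argument bounds the degree of the first relation that distinguishes $G$ from a free quantum group. In Section~\ref{sec.square}, we decompose the tensor square of the fundamental representation. In Sections \ref{sec.perm} and~\ref{sec.orth}, we turn this asymptotic information into exact relations. For the Lie type cases we use the classifications of singly generated planar algebras due to Liu \cite{Liu15} and to C.~Jones, Liu and Ren \cite{JLR19}.

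\section{Preliminaries}

\subsection{Invariant tensors}
We refer to \cite{NT13} for compact quantum groups. Let $G\subset O_N^+$ have fundamental representation $V=\C^N$ and Hopf $*$-algebra $\Pol G$. Its Haar state $h$ is a trace. For a unitary representation $X$ we write $u_X$ for its matrix, $d_X$ for its dimension, $\chi_X$ for its character and $\Lin(X)$ for the space of all operators on $X$. The projection onto a subrepresentation $X$ is $P_X$. The symbol $\|\cdot\|$ denotes the Hilbert--Schmidt norm, and $\|\cdot\|_\infty$ the operator norm. The \emph{projective version} $PG$ is the image of $G$ in the representation $V\otimes V$. A \emph{twist} is a unitary $2$-cocycle twist, or equivalently a monoidally equivalent quantum group with the same dimensions \cite{BDV06}.

Invariant tensors are preserved by cyclic rotation of the legs and by contraction of neighbouring legs, and intertwiners are rotated invariant tensors. Let $\E$ be the orthogonal projection onto invariant tensors or intertwiners. It commutes with rotations and with multiplication by intertwiners, and $\E(1\otimes T\otimes1)=1\otimes\E T\otimes1$.

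The \emph{marginal} of an invariant unit tensor on some cyclically consecutive legs is its reduced density matrix there. It is a positive intertwiner of trace one. So, if it is supported on irreducible summands of dimension at least $d$, its operator norm is at most $1/d$.

\begin{lem}\label{L.iso}
Let $T\in\Lin(X)$, and let $y\in\Lin(Y)=Y\otimes\bar Y$ lie in an irreducible subrepresentation $Z$. Then $\|\E(T\otimes y)\|\le\|T\|\,\|y\|/\sqrt{d_Z}$.
\end{lem}
\begin{proof}
After a rotation, $T\otimes y$ is a product vector in $(\bar X\otimes X)\otimes Z$. Every invariant unit vector of this space has marginal $1/d_Z$ on $Z$.
\end{proof}

Let $V_k\subset V^{\otimes k}$ be the common kernel of the contractions of neighbouring legs, and put $d_k:=\dim V_k$. These are the irreducible representations of $O_N^+$, and $V_k\otimes V=V_{k+1}\oplus V_{k-1}$. The space $V_k$ is irreducible for $G$ if and only if $\End(V^{\otimes k})$ is spanned by non-crossing pairings. A tensor is \emph{uncappable} if it is killed by all contractions of cyclically neighbouring legs. If $\ell$ is minimal with $V_\ell$ reducible, then the uncappable invariant tensors of degree $2\ell$ are the traceless elements of $\End(V_\ell)$.

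\subsection{Quantum automorphism groups}
Let $A$ be a $C^*$-algebra of dimension $n\ge4$. Let $\tr$ be the normalized trace of its regular representation; it defines the inner product on $A$. An ergodic action on $A$ that preserves a trace preserves $\tr$. The quantum automorphism group $\Aut^+(A)$ is a twist of $S_n^+=\Aut^+(\C^n)$. Its irreducible representations $B_0=\C$, $B_1=A\ominus\C$, $B_2,\dots$ obey the fusion rules of $SO_3$ \cite{Wan98,Ban99}.

For any action $\alpha$ on $A$, the character $\chi_A$ is positive in every $*$-representation. Indeed, it is the sum, over the blocks of $A$, of $\sum_{i,j}(\omega_{ij}\otimes\id)\alpha(E_{ij})$, where $\omega_{ij}$ are dual to the matrix units $E_{ij}$, and $\alpha$ is completely positive.

If $G$ acts ergodically on $A$, the equivariant bimodules over $\C$ and $A$ form a rigid $C^*$-$2$-category. Let $\iota$ be $A$ viewed as a right $A$-module. Then $\iota\bar\iota=A$ and $\dim\iota=\sqrt n$. Let $U_k$ and $U_k'$ be the Jones--Wenzl summands of the words $\iota\bar\iota\iota\cdots$ and $\bar\iota\iota\bar\iota\cdots$ of length $k$. Thus $U_{2k}=B_k$. The endomorphism spaces of both words are isomorphic to $\Fix(A^{\otimes k})$. In particular, $U_k$ and $U_k'$ are simple if $G$ and $\Aut^+(A)$ have the same invariant tensors of degree $k$.

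\subsection{Reflections}
Assume that $V$ is irreducible and that $r=1-2e$ is a reflection of $G$, where $e=vv^*$ for a unit vector $v\in\R^N$. It acts on every representation $X$ by a symmetry $r_X$, whose eigenvectors we call \emph{even} and \emph{odd}. Put
$$e_X:=(1-r_X)/2,\qquad m_X:=\Tr e_X,\qquad e^\circ:=e-1/N.$$
Let $e_i$ be $e$ acting on the $i$-th leg of $V^{\otimes k}$. We have $e_{V^{\otimes k}}\le\sum_ie_i$ and $\Tr(P_Xe_i)=d_X/N$, so
\begin{equation}\label{eq.rank}
m_X\le k\,d_X/N\qquad\text{for }X\subset V^{\otimes k}.
\end{equation}
An invariant tensor $\xi$ is even, and therefore
\begin{equation}\label{eq.partner}
\|e_1\xi\|^2=\|\xi\|^2/N,\qquad e_1\prod_{j\ne1}(1-e_j)\,\xi=0.
\end{equation}
In particular $\|\xi\|^2/N\le\sum_{j\neq1}\|e_1e_j\xi\|^2$. So the vector $v$ never occurs on one leg alone. This is our substitute for the blocks of a partition.

\section{The problem and the main result}\label{sec.main}

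\begin{defn}
A quantum group $G\subset O_N^+$ is \emph{generated by reflections} if every irreducible representation on which all reflections of $G$ act trivially is trivial. It is \emph{irreducible} if $V$ is. An irreducible $G$ is \emph{monomial} if $M_N=V\otimes V$ has an invariant unital $*$-subalgebra of dimension $N$.
\end{defn}

For a compact group, the first notion is the usual one. Every irreducible subgroup of $H_N^+$ is monomial, since it preserves the diagonal matrices.

\begin{prob}
Determine the irreducible non-monomial quantum groups generated by reflections.
\end{prob}

For classical groups and $N\ge9$, the answer is $S_{N+1}$ and $O_N$; the finite case is Coxeter's \cite{Cox34}. For quantum groups, even the much narrower questions about subgroups between $S_N$ and $S_N^+$, or between $O_N^*$ and $O_N^+$, are listed as open in \cite{GW19}. Banica and Bichon \cite{BB09} conjectured that the first inclusion is maximal. This was known for $N\le5$ \cite{BB09,Ban21}, and McCarthy \cite{McC26} recently excluded counterexamples with a relation of degree at most six or with three crossing terms. The inclusion $O_N\subset O_N^*$ is maximal by \cite{BBCC13}.

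\begin{thm}\label{T.main}
There is $N_0$ such that the following holds for all $N\ge N_0$. Let $G\subset O_N^+$ be irreducible, generated by reflections and not monomial. Then one of the following is true.
\begin{enumerate}
\item $G=\Aut^+(A)$ for a $C^*$-algebra $A$ of dimension $N+1$, and $V=A\ominus\C$.
\item $G$ is a twist of $S_{N+1}$, and $V$ corresponds to the standard representation.
\item $G=O_N^+$.
\item $PG$ is a twist of $PO_N$, $PSO_N$, $PSp_N$ or $PU_N$.
\end{enumerate}
\end{thm}

Here $Sp_N\subset U_N$. In particular, a finite quantum group satisfying the hypotheses is a twist of $S_{N+1}$. The proof also gives the following.

\begin{cor}\label{C.max}
For large $N$, there is no quantum group strictly between $S_N$ and $S_N^+$, and none strictly between $O_N^*$ and $O_N^+$.
\end{cor}

\begin{rem}[On asymptotic notation]
We argue with a sequence of quantum groups with $N\to\infty$, and we pass to subsequences without comment. It suffices to show that every such sequence has members satisfying the conclusion. The symbols $O$, $o$ and $\sim$ refer to this sequence, and assertions are meant for all sufficiently large $N$.
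\end{rem}

\section{A positivity argument}\label{sec.pos}

The next lemma is a concrete form of the fact that a tensor product of unitary half-braidings is again one; compare the multipliers of Popa and Vaes \cite{PV15}.

\begin{lem}\label{L.pos}
Let $g$ be a classical point of $G$ and let $x$ be a vector in a representation $Y$. For a representation $X$, define
$$T_X\colon Y\otimes X\to X\otimes Y,\qquad y\otimes\eta\mapsto\langle y,x\rangle\,g_X\eta\otimes x.$$
There is a positive functional $\omega$ on $\Pol G$ with $\|\E T_X\|^2=\omega(\chi_X)$ for all $X$.
\end{lem}
\begin{proof}
On $L^2(G)$, consider left multiplication composed with conjugation by $g$, and right multiplication composed with the antipode. These are commuting $*$-representations, since $h$ is a trace. Composing their product with the comultiplication gives a $*$-representation $\pi$ with
$$\pi(\chi_X)f=\sum_{i,j}(g_X^*u_Xg_X)_{ij}\,f\,\big((u_X)_{ij}\big)^*.$$
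Put $f:=\sum_{a,b}\bar x_a(u_Y)_{ab}x_b$. Writing $\E T_X=(\id\otimes h)(u_{X\otimes Y}T_Xu_{Y\otimes X}^*)$ in coordinates, we get
$$\langle\E T_X,T_X\rangle=\sum_{i,j}h\Big((g_X^*u_Xg_X)_{ij}\,f\,\big((u_X)_{ij}\big)^*f^*\Big)=\langle\pi(\chi_X)f,f\rangle.\qedhere$$
\end{proof}

\begin{prop}\label{P.long}
Let $n=\dim A$ be large. Suppose that $G\subsetneq\Aut^+(A)$ has a classical point $g$ with $n/2\le\Tr g_A\le n-1$. Then $B_{10}$ is reducible for $G$.
\end{prop}
\begin{proof}
Otherwise, let $l\ge10$ be maximal with $B_l$ irreducible. Then $B_0,\dots,B_l$ are irreducible, and $B_{2l+1}$ or $B_{2l+2}$ has an invariant vector. Hence $B_l$ embeds in $B_{l+2}$.

We have $\chi_{B_k}=\Pi_k(\chi_A)$, where $\Pi_k(s+2+s^{-1})=\sum_{|i|\le k}s^i$. Write $n=q+2+q^{-1}$ and $\Tr g_A=s+2+s^{-1}$, so that $n/3\le s\le q-1$. Put
$$b_k:=\dim B_k,\quad a_k:=\Tr g_{B_k},\quad \theta:=s^2/q\ge n/9,\quad t_0:=\theta+2+\theta^{-1}.$$
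Summing the geometric series shows that, for a number $\gamma$ independent of $k$,
$$a_k^2/b_k=\gamma\,\Pi_k(t_0)+O(2^{-k})$$
uniformly in $k$ and $n$. By Lemma~\ref{L.pos} with $Y=\C$, there is a positive measure $\nu$ on $[0,n]$ with $\int\Pi_k\,d\nu=\|\E g_{B_k}\|^2$. The functional $\Lambda:=\nu-\gamma\delta_{t_0}$ therefore satisfies
\begin{equation}\label{eq.Lambda}
\Lambda(\Pi_k)=\|\E g_{B_k}-a_k/b_k\|^2+O(2^{-k}).
\end{equation}
The first term vanishes for $k\le l$.

Let $j:=\lfloor l/2\rfloor-1$ and $F(t):=(t-t_0)^2\,\Pi_j(t)^2$. This monic polynomial has degree $l-1$ or $l$. We have $\Pi_j^2=\sum_{k\le2j}\Pi_k$ and $(t-2)\Pi_k=\Pi_{k+1}+\Pi_{k-1}$ for $k\geq1$. So, for $i\le3$, all coefficients of $t^iF$ in the basis $(\Pi_k)$ are $O(n^2)$. Hence $\Lambda(F)=O(n^2)$. Since $F\ge0$ and $F(t_0)=0$,
$$0\le\Lambda(t^iF)=\int t^iF\,d\nu\le n^3\Lambda(F)=O(n^5)\qquad(i\le3).$$
It follows that $\Lambda(\Pi_{l+1})=O(n^5)$, and then that $\Lambda(\Pi_{l+2})=O(n^7)$. The constants do not depend on $l$.

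On the other hand, $\E g_{B_{l+2}}$ equals $a_l/b_l$ on the copy of $B_l$. Since $s/q\le1-1/n$, the first term of \eqref{eq.Lambda} for $k=l+2$ is at least
$$b_l\Big(\frac{a_l}{b_l}-\frac{a_{l+2}}{b_{l+2}}\Big)^2\ge c\,\theta^ln^{-2}\ge c\,9^{-10}n^8$$
with an absolute constant $c>0$. This is a contradiction.
\end{proof}

\section{The tensor square}\label{sec.square}

Let $G$ be irreducible with a reflection $r$. We identify $V\otimes V$ with $M_N$. Then $r$ acts by conjugation, $e_1$ is left multiplication by $e$, and the matrix product is an intertwiner. For a subrepresentation $Y\subset M_N$ put $w_Y:=\|P_Y(e)\|^2$. Since $e_{V\otimes V}=e_1+e_2-2e_1e_2$,
\begin{equation}\label{eq.dmw}
d_Y/N=m_Y/2+w_Y.
\end{equation}
Let $C_r$ be the largest subrepresentation of $M_N$ on which $r$ acts trivially.

\begin{lem}\label{L.Cr}
Suppose that $G$ is generated by reflections. Then either $C_r=\C$, or $e\in C_r$ and $G$ is monomial.
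\end{lem}
\begin{proof}
The space $C_r$ is a unital $*$-subalgebra commuting with $e$, so it acts on $v$ by a character. Let $f\in C_r$ be the central support of this character and let $l$ be its rank. The projection of $e$ to $C_r$ is $f/l$, so $\dim C_r=N/l$ by \eqref{eq.dmw}. If $l=1$, the second alternative holds. If $l\ge2$, then every reflection acts trivially on $C_r\ominus\C$ by \eqref{eq.rank}. So this space consists of invariant vectors, and it is zero.
\end{proof}

\begin{prop}\label{P.square}
Suppose that $C_r=\C$. Then $V\otimes V=\C\oplus B\oplus W$ with the following properties.
\begin{enumerate}
\item Either $B=0$, or $B$ is irreducible with $d_B\sim N$ and $m_B=1$. In the latter case $P_B(y^2)\ne0$, where $y$ spans the odd part of $B$.
\item Either $W$ is irreducible, or $W=W_+\oplus W_-$ with inequivalent irreducible summands of dimension $\sim N^2/2$. In the latter case $\beta:=P_{W_+}-P_{W_-}$ satisfies $\|e_1\beta-\beta e_2\|^2=o(N)$.
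\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: an inequality.} Put $\tau:=N\E(e\otimes e)$. Its normalized trace on a subrepresentation $Y$ is $\tau_Y=Nw_Y/d_Y$. By \eqref{eq.dmw}, we have $\tau=1$ on $\C$ and $0\le\tau\le2/3$ on the complement. For $i=1,2$ define
$$\sigma_i(Y):=N\|P_Ye_iP_Y\|^2/d_Y=N\|e_iP_Ye_i\|^2/d_Y.$$
View $P_Y/\sqrt{d_Y}$ as an invariant unit tensor with four legs. Its $i$-th input and $i$-th output are neighbours, and $\sigma_i(Y)$ is the expectation of $\tau$ acting on these two legs. The trivial representation has weight $d_Y/N^2$ on them. Hence
\begin{equation}\label{eq.upper}
\sigma_i(Y)\le d_Y/N^2+2/3.
\end{equation}
Moreover $0\le e_Y\le P_Ye_1P_Y+P_Ye_2P_Y$, so $m_Y\le2\sum_i\|P_Ye_iP_Y\|^2$. By \eqref{eq.dmw}, this reads
\begin{equation}\label{eq.lower}
1-\tau_Y\le\sigma_1(Y)+\sigma_2(Y).
\end{equation}

\emph{Step 2: there are at most $18$ non-trivial summands.} Let a non-trivial irreducible $Y$ have multiplicity $n_Y$ in $V\otimes V$. The $V$-isotypic part $Z$ of $Y\otimes V$ is a sum of $n_Y$ copies of $V$. Taking the trace of $e_{Y\otimes V}=e_Y\otimes1+1\otimes e-2e_Y\otimes e$ on $Z$ gives
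$$n_Y=n_YNm_Y/d_Y+n_Y-2\Tr\big(P_Z(e_Y\otimes e)\big).$$
The last trace is at most $m_Y\neq0$, so $n_Y\le2d_Y/N$.

Choose an orthogonal decomposition of $V\otimes V$ into irreducibles $Y$ on which $\tau$ is scalar. The tensors $P_Y/\sqrt{d_Y}$ are orthonormal. So $\sum_Y\sigma_i(Y)$ is at most the trace of $\tau$ on $\Fix(V^{\otimes4})$, which is $\sum_Y\tau_Yn_Y\le1+2\sum_Yw_Y\le3$. By \eqref{eq.lower}, there are at most $18$ non-trivial summands.

We may thus assume that each summand satisfies $d_Y=O(N)$ or $d_Y/N\to\infty$. Let $Y_0=\C\oplus B$ be the sum of the first kind and $W$ the sum of the second. On $W$ we have $\|\tau\|_\infty\to0$.

\emph{Step 3: the part $B$.} Suppose $B\ne0$. The product $Y_0\otimes Y_0\to M_N$ has squared norm $d_{Y_0}^2/N=O(N)$. Its component in $W$ is an intertwiner, so its operator norm tends to zero. Consequently, the $\|\cdot\|$-bounded sequences of matrices whose distance from $Y_0$ tends to zero form a $*$-algebra $\mathcal S$.

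We claim that $e\notin\mathcal S$ along any subsequence. Otherwise $\|(1-P_{Y_0})e_1P_{Y_0}\|_\infty\to0$. The rank of $e_1P_{Y_0}$ is at most $m_{Y_0}+1=O(1)$, because $e_1$ maps even matrices to $\C e$. So $\sigma_1(Y_0)\to1$, contradicting \eqref{eq.upper}.

Take a self-adjoint odd element $y=vb^*+bv^*$ of $B$, with a unit vector $b\perp v$. Then $z:=y^2=e+bb^*$ lies in $\mathcal S$. If $m_B\ge2$, there is a second such element $y'=vc^*+cv^*$ with $b^*c=i\gamma$, $\gamma\in\R$. We compute
$$zy'^2=e+i\gamma\,bc^*,\qquad yzy'z=i\gamma(e-bb^*).$$
If $\gamma\to0$, the first formula gives $e\in\mathcal S$; otherwise the second one does. Hence $m_B=1$ and $B$ is irreducible. Also $P_B(y^2)\ne0$, since $z\in\mathcal S$.

The rank one projections $f_\pm:=(z\pm y)/2$ lie in $\mathcal S$. The compression of $Y_0$ by $a\mapsto f_+af_-$ tends to zero, since otherwise $\mathcal S$ would contain all of $zM_Nz$, including $e$. So $e-z/2$ is asymptotically orthogonal to $Y_0$. Therefore $w_B\to1/2$, $d_B\sim N$ and $\tau_B\to1/2$.

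\emph{Step 4: the part $W$.} We claim that $\sigma_i(Y)=d_Y/N^2+o(1)$ for every irreducible $Y\subset W$. This is clear if $B=0$. Otherwise, the invariant tensors whose two legs in question lie in $B$ form a line. Let $\lambda_Y$ be the squared norm of the projection of $P_Y/\sqrt{d_Y}$ to this line. Then
$$\sigma_i(Y)=d_Y/N^2+\lambda_Y/2+o(1),$$
and the same holds for $Y=B$. Testing $P_Be_iP_B$ on $y/\sqrt2$ and $z/\sqrt2$ gives $\sigma_i(B)\ge1/2-o(1)$, so $\lambda_B\to1$. By Bessel's inequality $\lambda_Y\to0$, as claimed.

Now \eqref{eq.lower} gives $d_Y\ge(1/2-o(1))N^2$. So $W$ has at most two summands. If it has two, then $\|e_iP_{W_\pm}e_i\|^2\sim N/4$ and $\Tr(e_iP_{W_\pm})\sim N/2$. This gives $\|e_iP_{W_\pm}e_i-e_i/2\|^2=o(N)$, so $\|e_i\beta e_i\|^2=o(N)$. As $\beta$ commutes with $e_1+e_2-2e_1e_2$, both $e_1\beta$ and $\beta e_2$ are within $o(\sqrt N)$ of $e_1\beta e_2$.

If $W_+\cong W_-$, this estimate holds for three Pauli matrices $\beta,\beta',\beta''=-i\beta\beta'$ in $\End(W)$. Then $e_1\beta''$ is within $o(\sqrt N)$ of both $\beta''e_1$ and $\beta''e_2$. This is impossible, since $\|\beta''(e_1-e_2)\|^2\sim2N$.
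\end{proof}

\section{Quantum groups of permutation type}\label{sec.perm}

A \emph{transposition} of $A=\C p_1\oplus\C p_2\oplus A'$ is the automorphism that exchanges the central projections $p_1,p_2$ and fixes $A'$ pointwise.

\subsection{Constructing the algebra}
Let $G$ be as in Theorem~\ref{T.main}. By Lemma~\ref{L.Cr}, Proposition~\ref{P.square} applies to each of its reflections. We assume here that $B\ne0$.

\begin{lem}\label{L.alg}
The representation $A:=\C\oplus B$ has an invariant $C^*$-algebra structure for which $r$ is a transposition. The representation $B_2$ is irreducible, or it is the sum of two inequivalent irreducibles of dimension $\sim N^2/2$.
\end{lem}
\begin{proof}
The representation $B$ is orthogonal in a self-adjoint basis. Every reflection of $G$ acts on it as a reflection, so the image of $G$ in $O_{d_B}^+$ is generated by reflections. Let $y\in B$ be an odd self-adjoint unit vector and put $\mu(a,b):=P_B(ab)$. Since $\mu(y,y)\ne0$, the vector $y\otimes y$ has a non-zero component in a copy of $B$. So the second alternative of Lemma~\ref{L.Cr} fails for $B$, and Proposition~\ref{P.square} gives $B\otimes B=\C\oplus B\oplus W$, with $W$ as described there.

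Consider the following invariant forms in $a,b,c,d\in B$:
\begin{align*}
E&=\Tr(ab)\Tr(cd),& I&=\Tr\big(\mu(a,b)\mu(c,d)\big),\\
F&=\Tr(bc)\Tr(da),& H&=\Tr\big(\mu(b,c)\mu(d,a)\big).
\end{align*}
The invariant forms are spanned by $E$, $F$, $I$, together with $\beta$ if $W$ splits. Set $a=c=y$ and let $b,d\perp y$. Then $E$ and $F$ vanish. By parity, $\mu(y,b)=\mu(b,y)=\Tr(y^2b)\,y$, so $I$ and $H$ give the same bilinear form of rank one. The form obtained from $\beta$ has unbounded rank. Hence $H-I$ is a combination of $E$ and $F$. It changes sign under rotation, so
$$H-I=\alpha(E-F).$$
Contracting the first two legs gives $\mu\mu^*=\alpha(d_B-1)$, so $\alpha>0$.

The identity $I+\alpha E=H+\alpha F$ says that $a\cdot b:=\alpha\Tr(ab)1+\mu(a,b)$ extends to an associative product on $A$. We obtain a $*$-algebra with a faithful invariant trace, that is, a $C^*$-algebra. Its odd part is $\C y$, so $y$ and $y\cdot y$ span an ideal. This ideal is isomorphic to $\C^2$, and $r$ is the corresponding transposition.
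\end{proof}

\begin{lem}\label{L.VB}
We have $V\cong B$.
\end{lem}
\begin{proof}
Put $n:=\dim A\sim N$. Since $\dim\Mor(V,A\otimes V)=2$, the equivariant $A$-module $A\otimes V$ is the sum of two simple submodules, each containing a copy of $V$. Let $X$ be one of them. Rotating the projection onto $X$ gives an intertwiner $\phi\colon A\to M_N$ such that $\phi(p_i)$ is the projection onto the fibre $p_iX\subset V$. Let $k$ be the rank of $\phi(p_1)$; we may assume $k\le N/2$.

By invariance, $\Tr\phi(a)=kn\tr(a)$. So $d_X=kn$ and $\|\phi(p_1-1/n)\|^2=k(N-k)/N$. As $\phi|_B$ is a multiple of an isometry,
$$\|\phi(p_1)-\phi(p_2)\|^2=\frac{2n}{n-1}\cdot\frac{k(N-k)}N.$$
The matrix on the left is odd, so it has rank at most two, and it is a contraction. Thus $k=1$.

The complement of $V$ in $X$ has dimension $n-N=o(N)$ and embeds in $V^{\otimes3}$. By \eqref{eq.rank}, it consists of invariant vectors. If it were zero, then $V$ would be an equivariant $A$-module and $G$ would be monomial. So $A\otimes V$ has an invariant vector, which means $V\cong B$.
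\end{proof}

In the rest of this section, $G$ is any subgroup of $\Aut^+(A)$ containing a transposition $r=1-2e$, with $B=B_1$ irreducible and $n=\dim A\to\infty$. Put $z:=p_1+p_2$ and $x:=z-2/n\in B$. Then $\|x\|^2\sim2/n$, and $e$ is dominated by the operator of multiplication by $z$.

\subsection{The free case}\label{secc.freeperm}

\begin{prop}\label{P.freeperm}
If $B_2$ is irreducible, then $G=\Aut^+(A)$.
\end{prop}
\begin{proof}
First apply Lemma~\ref{L.pos} to $x$ and $g=1$. We have $\omega(1)=\|x\|^4/(n-1)=O(n^{-3})$. The Cauchy--Schwarz inequality gives $|\Tr(T_BP)|\le\|x\|^2\Tr(P)/(n-1)$ for every projection $P\in\End(B\otimes B)$. We use this for the summands $\C$ and $B$, and we use $\Tr T_B=\|x\|^2$ for the remaining summand $B_2$. The result is $\omega(\chi_B)=O(n^{-3})$. Since $0\le\chi_A\le n$, it follows that
\begin{equation}\label{eq.smallT}
\|\E T_{B_k}\|^2=\omega(\chi_{B_k})=O(n^{k-4})\qquad\text{for fixed }k\ge1.
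\end{equation}

Suppose $G\ne\Aut^+(A)$. Let $\xi$ be an invariant unit tensor orthogonal to those of $\Aut^+(A)$, of least possible degree $M$. Then $M\ge5$, and $M\le20$ by Proposition~\ref{P.long}. By minimality, any $k$ consecutive legs of $\xi$ lie in $B_k$. From \eqref{eq.partner} we get
$$\frac1{n-1}\le\sum_{j\ne1}\langle z_{(1)}z_{(j)}\xi,\xi\rangle,$$
where $z_{(j)}$ multiplies the $j$-th leg by $z$. We show that each term is $O(n^{-3/2})$, which is a contradiction.

After a rotation, the two legs are the first and last of $k+2$ consecutive legs, where $2k+2\le M$. If $k=0$, their marginal is $P_{B_2}/\dim B_2$, and the term is $O(n^{-2})$. Let $k\ge1$. Let $A^{\rm op}\otimes\Lin(B_k)\otimes A$ act on these legs, by right multiplication on the first and left multiplication on the last. Let $D$ be the density of the vector state of $\xi$ with respect to $\tr\otimes\Tr\otimes\tr$. It is a planar contraction of $\xi$ with its adjoint, so it is an invariant tensor.

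The element $D':=(\id\otimes\id\otimes\tr)D$ is an endomorphism of $\bar\iota B_k=U'_{2k+1}\oplus U'_{2k-1}$. It is supported on the first and larger summand, because $k+1$ consecutive legs of $\xi$ lie in $B_{k+1}$. This summand is simple, since $2k+1<M$. Hence $\|D'\|_\infty\le2/\dim B_k$. The Pimsner--Popa inequality $D\le nD'\otimes1$ now gives $\|D\|^2\le\|D\|_\infty=O(n^{1-k})$.

Our term equals $4/n^2+\langle D,x\otimes1\otimes x\rangle$, and $x\otimes1\otimes x$ is a rotation of $T_{B_k}$. By \eqref{eq.smallT}, the term is at most $4/n^2+\|D\|\,\|\E T_{B_k}\|=O(n^{-3/2})$.
\end{proof}

\subsection{The symmetric case}\label{secc.sym}

\begin{prop}\label{P.sym}
Suppose that $B_2=W_+\oplus W_-$ with inequivalent irreducible summands of dimension $\sim n^2/2$. Then $G$ is a twist of $S_n$, with $A$ corresponding to $\C^n$.
\end{prop}
\begin{proof}
The objects $U_3$ and $U_3'$ are simple, and $U_4'$ has two simple summands. Let $X$ be the smaller one and $d\le n^2/2$ its dimension. Let $T\in A^{\rm op}\otimes\Lin(A)\otimes A$ be the projection of $\bar\iota A\iota$ onto $X$. In Steps 1 and 2, we use the trace $\Tr:=n\tr$ on the outer factors. Then $\Tr T=nd$, and non-zero projections have trace at least one.

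\emph{Step 1: $d=n-2$.} Define the equivariant map
$$\Phi\colon A\to\Lin(A)\otimes A,\qquad\Phi(a):=(\Tr\otimes\id\otimes\id)\big((a\otimes1\otimes1)T\big).$$
The elements $T_i:=\Phi(p_i)$ are projections of trace $d$. We have $\Phi(1)=\frac d{n-2}Q$, where $Q$ is the projection of $A\iota$ onto $U_3$. Likewise $(\id\otimes\Tr)T_1=\frac d{n-2}Q_1$, where $Q_1\in\Lin(A)$ is the projection onto $\{1,p_1\}^\perp$.

The form $\Tr(\Phi(a)\Phi(b))$ is invariant, so it is a combination of $\Tr(ab)$ and $\Tr(a)\Tr(b)$. Evaluating it at $(p_1,p_1)$ and $(p_1,1)$, we find
$$\gamma:=\Tr(T_1T_2)=\frac{d(d-n+2)}{(n-1)(n-2)}.$$
Put $T_i':=T_i(1\otimes(1-z))$. Invariance under $r$ gives $T_2'=rT_1'r$, with $r$ acting in $\Lin(A)$. So
$$\|T_1'-T_2'\|^2\le8\Tr(T_1'e)\le\frac{8d}{n-2}\Tr(Q_1e),$$
and $\Tr(Q_1e)<1/2$. The rest of $T_1-T_2$ is a contraction supported on $1\otimes z$, which has trace $2n$. Therefore
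$$2(d-\gamma)=\|T_1-T_2\|^2\le2n+\frac{4d}{n-2}.$$
As $\gamma\le(1/2+o(1))d$, this gives first $d=O(n)$ and then $d\le n+O(1)$.

The complement of $U_3$ in $\iota X$ has dimension $\sqrt n\,(d-n+2)=O(\sqrt n)$. But $\iota X\subset\iota U_4'\cong B_2\iota$. By Frobenius reciprocity, every simple summand of $B_2\iota$ has dimension at least $\min d_{W_\pm}/\sqrt n$. So the complement is zero and $d=n-2$.

\emph{Step 2: a crossing.} Now $\gamma=0$, so $T_1'rT_1'=0$. Hence $\Tr T_1'=2\Tr(T_1'e)<1$, and $T_1'=T_2'=0$. The same argument applies with the two outer factors exchanged. Thus $T(z\otimes1\otimes1)=T(1\otimes1\otimes z)$, and $\Phi(z)=Q(1\otimes z)$.

Write $1-Q=j_1j_1^*+j_2j_2^*$ with isometries $j_s\in\Mor(\iota,A\iota)$. Let $A$ act on $\iota$ by left multiplication and define
$$\Sigma(a\otimes b):=\Big(\Phi(a)+\sum_sj_s\,a\,j_s^*\Big)(b\otimes1).$$
Then $\Sigma\in\End(A\otimes A)$, and
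\begin{equation}\label{eq.flip}
\Sigma(a\otimes b)=b\otimes a\qquad\text{for }a\in\{1,z\},\ b\in A.
\end{equation}

\emph{Step 3: $\Sigma$ is a symmetry.} The vectors $1$ and $z$ generate the representation $A$. So an intertwiner defined on $A\otimes Y$ vanishes as soon as it vanishes on $1\otimes Y$ and $z\otimes Y$. By \eqref{eq.flip}, the iterates $A\otimes A^{\otimes k}\to A^{\otimes k}\otimes A$ of $\Sigma$ are therefore natural with respect to all intertwiners between the $A^{\otimes k}$. For the same reason, $\Sigma$ preserves $B\otimes B$, it is the flip on the complement, and it does not change the product of $A$.

The vector $x\otimes x$ is fixed by $\Sigma$. Its components in $\C$, $B$ and $B_2$ are non-zero, the last two having relative weight tending to $1/2$. So $\Sigma=1$ on $\C$, on $B$ and, say, on $W_+$. Evaluating the scalar partial traces at $x$, we get $\Tr\Sigma=n-1$ and $\Tr\Sigma^*\Sigma=(n-1)^2$ on $B\otimes B$. Hence $\Sigma=-1$ on $W_-$.

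Thus $\Sigma$ defines a unitary symmetry with trivial twist on the representation category of $G$. By the Doplicher--Roberts theorem \cite{DR89}, this is the representation category of a compact group $K$. The algebra $A$ becomes commutative, so $K\subset S_n$, and $K$ is doubly transitive. The ring homomorphism $Y\mapsto\Tr r_Y$ is evaluation at some element of $K$. This element has $n-2$ fixed points, so it is a transposition and $K=S_n$.
\end{proof}

\section{Quantum groups of orthogonal type}\label{sec.orth}

Let $G\ne O_N^+$ be as in Theorem~\ref{T.main}, now with $B=0$. Let $\ell\ge2$ be minimal with $V_\ell$ reducible. Proposition~\ref{P.long}, applied to $PG\subsetneq\Aut^+(M_N)$, gives $\ell\le20$.

\subsection{The first relation}\label{secc.first}

\begin{lem}\label{L.descent}
Suppose $\ell\ge3$ and fix $k$. Let $X\subset V^{\otimes k}$ be irreducible, and let $0\ne Y\subset X\otimes V$ have dimension $o(Nd_X)$. Put $s_X:=N\E(e_X\otimes e^\circ)$. Then
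$$\Tr\big(P_Y(e_X\otimes e)\big)\sim d_Y/N,\qquad d_Y\le(1+o(1))\|s_X\|^2\le(1+o(1))\,m_X.$$
\end{lem}
\begin{proof}
Let $e'$ be $e$ on the last leg. As in Step 1 of Proposition~\ref{P.square},
$$N\|P_Ye'P_Y\|^2/d_Y\le d_Y/(Nd_X)+\tau_{V_2}\to0.$$
By \eqref{eq.rank} and the Cauchy--Schwarz inequality, $\Tr(e_Ye')=o(d_Y/N)$. This trace equals $d_Y/N-\Tr(P_Y(e_X\otimes e))$, which proves the first formula. It follows that $\Tr(P_Ys_X)\sim d_Y$, so $d_Y\le(1+o(1))\|s_X\|^2$. The last inequality is Lemma~\ref{L.iso}.
\end{proof}

\begin{prop}\label{P.first}
We have $\ell\le3$, and $V_\ell=X_+\oplus X_-$ with inequivalent irreducible summands of dimension $\sim N^\ell/2$. The operator $\beta:=P_{X_+}-P_{X_-}$ satisfies
\begin{equation}\label{eq.beta}
\|e_i\beta-\beta e_{\ell+1-i}\|^2=o(N^{\ell-1})\qquad(1\le i\le\ell).
\end{equation}
\end{prop}
\begin{proof}
For $\ell=2$ this is Proposition~\ref{P.square}. Let $\ell\ge3$ and put
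$$t_k:=N\E(e^\circ\otimes P_{V_k}\otimes e^\circ),\qquad c_k:=\|t_k\|^2/d_k.$$
Apply Lemma~\ref{L.pos} to $g=1$ and $\sqrt Ne^\circ\in V\otimes V$. It gives $c_k=\int t^k\,d\nu+o(1)$ for a positive measure $\nu$ on $[-1,1]$ of mass $c_0\to1$. So $c_k\le1+o(1)$, and we have the following.
\begin{itemize}
\item[(i)] If $c_k\to1$ for some $k\ge1$, then $c_2\to1$. If $k$ is odd, then also $c_1\to1$.
\item[(ii)] If $1\le k<\ell-2$, then $c_k\to0$.
\end{itemize}
To see (ii), note that $\End(V^{\otimes(k+2)})$ is spanned by non-crossing pairings. These are asymptotically orthogonal, with squared norm $N^{k+2}$. The inner product of such a pairing with $Ne^\circ\otimes1\otimes e^\circ$ vanishes unless both factors $e^\circ$ lie on the same loop. In that case there are at most $k$ loops, since $k+1$ loops would require a crossing. So the inner product is $O(N^k)$, and $\|t_k\|^2=O(N^{k-2})$.

\emph{Case A: $V_\ell$ has an irreducible summand $Y$ with $d_Y=o(N^\ell)$.} We show that this is impossible. Write $P:=P_Y$. The partial trace of $P$ over the first leg is a multiple of $P_{V_{\ell-1}}$, so $\Tr(Pe_je_\ell)=O(d_Y/N^2)$ for $1<j<\ell$. Lemma~\ref{L.descent} with $X=V_{\ell-1}$ gives
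\begin{equation}\label{eq.ends}
\Tr(Pe_1e_\ell)\sim d_Y/N.
\end{equation}
Thus $\Tr(Pt_{\ell-2})\sim d_Y$, and
$$d_{\ell-1}/N\le d_Y\le(1+o(1))\|t_{\ell-2}P\|^2\le(1+o(1))\,c_{\ell-2}\,d_{\ell-2}.$$
Hence $d_Y\sim N^{\ell-2}$ and $c_{\ell-2}\to1$. By (i) and (ii), $\ell\le4$.

Suppose $\ell=3$. Write $Y\otimes V=V_2\oplus Z$. Then $d_Z=o(N^2)$ and $d_Z\equiv1$ modulo $N$. Lemma~\ref{L.descent} and \eqref{eq.rank} give $d_Z=O(1)$, so $d_Z=1$.

Suppose $\ell=4$. By \eqref{eq.ends}, $\Tr(P(e_1-e_4)^2)=o(N)$. Also $\Tr(Pe_2e_3)=O(1)$. So $e_Y$ is within $o(\sqrt N)$ of $(e_2+e_3)P$. By Lemma~\ref{L.iso}, $s_Y$ is then within $o(\sqrt N)$ of
$$(1\otimes t_2)(P\otimes1)+(1\otimes1\otimes t_1)(P\otimes1).$$
Taking partial traces of $P$, we see that the squared norm of the second term is at most $(d_Y/d_2)\|t_1\|^2$, which is $o(N)$ by (ii). That of the first is $(d_Y/d_3)\|t_2(P_{V_3}\otimes1)\|^2\sim N$, since both $\|t_2P\|$ and $\|t_2\|$ are $\sim N$. So $s_Y$ is a traceless endomorphism of $Y\otimes V$ with $\|s_Y\|^2\sim N$. Hence $Y\otimes V=V_3\oplus Y'$ with $Y'\ne0$, and Lemma~\ref{L.descent} gives
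$$N(d_Y-N^2+2)=d_{Y'}\le(1+o(1))N.$$
Therefore $d_Y=N^2-1$ and $d_{Y'}=N$. It follows that $Y'\otimes V=Y\oplus Z$ with $d_Z=1$.

In both cases $Z$ is a one-dimensional subrepresentation of $V^{\otimes6}$. It is non-trivial: otherwise $Y\cong V_{\ell-2}$, but $V_{\ell-2}$ occurs only once in $V_{\ell-1}\otimes V$. By \eqref{eq.rank}, all reflections act trivially on $Z$. This contradicts the assumption that $G$ is generated by reflections.

\emph{Case B: all summands of $V_\ell$ have dimension of order $N^\ell$.} Let $\xi$ be an uncappable invariant unit tensor of degree $2\ell$. Its marginals on $\ell$ consecutive legs have operator norm $O(N^{-\ell})$. So $\|e_ie_j\xi\|^2=O(N^{-2})$ for all distinct legs that are not opposite. By \eqref{eq.partner},
\begin{equation}\label{eq.opp}
\|(e_i-e_{i+\ell})\xi\|^2=O(N^{-2}).
\end{equation}
Hence $t_{\ell-1}$ has normalized trace $1+o(1)$ on the copy of $V_{\ell-1}$ in $V^{\otimes(\ell+1)}$ defined by $\xi$. Orthogonal tensors $\xi$ give orthogonal copies. As $c_{\ell-1}\le1+o(1)$, the tensor $\xi$ is unique up to a scalar, and $c_{\ell-1}\to1$. By (i) and (ii), $\ell=3$.

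So $\End(V_3)$ is spanned by $P_{V_3}$ and a self-adjoint uncappable element $S$. Normalize it by $\|S\|^2=d_3$. Then $\|S\|_\infty=O(1)$ and $S^2=P_{V_3}+bS$ for some $b\in\R$. By \eqref{eq.opp}, $\|e_iS-Se_{4-i}\|^2=O(N)$. So $S^2$ and $P_{V_3}$ commute with $e_1$ up to $O(\sqrt N)$, whereas $\|[S,e_1]\|^2\sim2N^2$. Thus $b\to0$ and $\|S-\beta\|_\infty\to0$, which proves the remaining claims.
\end{proof}

\subsection{Skein relations}\label{secc.skein}

Let $\beta_i$ be $\beta$ acting on the legs $i,\dots,i+\ell-1$. Put $\pi_j:=1$ for $j<\ell$ and $\pi_j:=\beta_{j-\ell+1}\pi_{j-\ell+1}$ otherwise. Let $\mathcal I_k$ be the ideal of $\End(V^{\otimes k})$ generated by the Jones projections $E_i$. It is spanned by the elements $(1\otimes a)E_1(1\otimes a')$ with $a,a'\in\End(V^{\otimes(k-1)})$.

\begin{lem}\label{L.span}
Fix $k$. Modulo $\mathcal I_k$, the algebra $\End(V^{\otimes k})$ is spanned by the elements $(1\otimes a)\pi_j^*$, where $a\in\End(V^{\otimes(k-1)})$, $j\le k$ and $j\equiv1$ modulo $\ell-1$.
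\end{lem}
\begin{proof}
Let $T$ be a unit vector orthogonal to $\mathcal I_k$ and to these elements. Then the partial trace $\Tr_1(T\pi_j)$ over the first leg vanishes for the stated $j$. The inputs of $T$ lie in $V_k$, and so do its outputs. The same holds for products of $T$ with the $\beta_i$. Write $\approx$ for equality up to $o(N^{-1/2})$.

Suppose that $j\le\ell$ consecutive legs of such a tensor lie in $V_j$. Their marginal then has operator norm $O(N^{-j})$. So applying $e$ to two of them gives $\approx0$. For $j=\ell$, the same bound and \eqref{eq.beta} allow us to move $e$ through $\beta$ on these legs.

Moving $e_j$ step by step, we get $e_1Te_j\approx e_1T\pi_je_{j'}\pi_j^*$ with $j'<\ell$. If $j'=1$, then $\Tr_1(T\pi_j)=0$ by assumption. If $j'=2$, the same is true because $\pi_j$ does not involve the first leg. So the first output and the first $j'$ inputs of $T\pi_j$ lie in $V_{j'+1}$, and $e_1Te_j\approx0$. Similarly $e_1e_jT\approx0$ for $j\ge2$, as $e_j$ can be moved to one of the positions $2,\dots,\ell$ without involving the first leg. This contradicts \eqref{eq.partner}.
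\end{proof}

Let $\tilde G\supset G$ be the quantum group whose intertwiners are generated by $\End(V^{\otimes\ell})$. Its invariant tensors form a subfactor planar algebra $\mathcal P$ with loop parameter $N$. By Lemma~\ref{L.span} and induction,
\begin{equation}\label{eq.agree}
\End_G(V^{\otimes k})=\End_{\tilde G}(V^{\otimes k})\qquad\text{for each fixed }k.
\end{equation}

We use two classification results for subfactor planar algebras with loop parameter $\delta>2$.

\begin{thm}[Liu \cite{Liu15}]\label{T.Liu}
Suppose that the planar algebra is generated by a three-dimensional $2$-box space. Suppose also that it has a Yang--Baxter relation: the products $(1\otimes a)(b\otimes1)(1\otimes c)$ of $2$-boxes span the same space as the products $(a\otimes1)(1\otimes b)(c\otimes1)$. Then it is a Fuss--Catalan planar algebra, a BMW planar algebra, or a member of a sequence for which $\delta$ is the cotangent of a rational multiple of $\pi$.
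\end{thm}

A BMW planar algebra has a braid generator with twist $\rho$ and eigenvalues $\rho^{-1},q,-q^{-1}$, where $\rho-\rho^{-1}=(\pm\delta-1)(q-q^{-1})$. Positivity of the trace forces $q$ to be a root of unity or $\pm\rho$ to be an integer power of $q$ \cite{Wen90}. For $q=\pm1$, one gets the planar algebra of $O_\delta$ or $Sp_\delta$.

\begin{thm}[{Jones--Liu--Ren \cite[Theorem~1.1]{JLR19}}]\label{T.JLR}
Suppose that the planar algebra is generated by a non-zero uncappable $3$-box $S$ satisfying Thurston's relations: for both shadings, two copies of $S$ joined by two strings give a non-zero multiple of the same diagram rotated by two legs, modulo diagrams with at most one $S$. Then it is the HOMFLY-PT planar algebra of quantum $SU_k$ for some $k\geq3$, with $q\ge1$ or $q$ a root of unity.
\end{thm}

In this case $\delta=[k]_q$, and the two summands of $V_3$ have dimensions $\delta^2[k\pm1]_q/[2]_q-\delta$.

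\begin{prop}\label{P.tilde}
The quantum group $P\tilde G$ is a twist of $PO_N$ or $PSp_N$ if $\ell=2$, and of $PU_N$ if $\ell=3$.
\end{prop}
\begin{proof}
For $\ell=2$, Lemma~\ref{L.span} with $k=3$ and its rotation give the Yang--Baxter relation. A Fuss--Catalan algebra would give a non-trivial summand of $V\otimes V$ of dimension less than $N$. The cotangent of a rational multiple of $\pi$ is never an integer greater than one. So $\mathcal P$ is a BMW planar algebra.

Let $\ell=3$. We check Thurston's relations for the element $S$ above. The ideal $\mathcal I_4$ has dimension $2^2+4^2=20$, and the quotient by it is spanned by $1,\beta_1,\beta_2,\beta_2\beta_1$. The $14$ non-crossing pairings and the $8$ tensors obtained from $S$ by adding a pair are linearly independent. So the space $\mathcal U$ of uncappable invariant tensors of degree $8$ has dimension at most $2$.

Put $w:=S_1S_2$, with indices as for $\beta$. Then $\|w\|\sim N^2$. The contractions of $w$ have norm $O(N^{3/2})$, so its distance from $\mathcal U$ is $o(N^2)$. The quotient by $\mathcal I_4$ is commutative or equal to $M_2$. In the latter case, $\Tr w=0$ shows that the anticommutator of the symmetries $\beta_1,\beta_2\in M_2$ tends to zero. Elements of $\mathcal I_4$ have rank $O(N^2)$, so in both cases $\|S_2S_1\mp w\|=o(N^2)$.

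Let $R$ be the rotation by one leg, in the direction for which $Rw\in\mathcal I_4$. Then $R^4w=w$, and $R^2w$ is a multiple of $S_2S_1$. Also $\langle Rw,w\rangle=O(N^3)$ by the rank bound. So $w$ and $Rw$ project to an asymptotically orthogonal basis of $\mathcal U$. On $\mathcal U$, the operator $R^2$ is thus an involution close to a scalar, so it equals $\pm1$. These are Thurston's relations.

It remains to show that $q=\pm1$. For $\ell=2$, put $D:=\pm N-1$ and $\gamma:=(d_{X_+}-d_{X_-})/D$. For $\ell=3$, put $\rho:=q^k$, $D:=N$ and $\gamma:=(d_{X_+}-d_{X_-})/N^2$. In both cases
$$\rho-\rho^{-1}=D(q-q^{-1}),\qquad\rho+\rho^{-1}=\pm\gamma(q+q^{-1}).$$
For $\ell=2$, the second equation follows by adding the traces of the braid generator and its inverse. For $\ell=3$, it follows from the dimension formula. Eliminating $\rho$, we get
$$(q-q^{-1})^2=\frac{4(\gamma^2-1)}{D^2-\gamma^2}.$$
Since $\gamma$ is rational and $o(N)$, this is a rational number tending to zero. It is also an algebraic integer, because $q$ is a root of unity or a solution of $[k]_q=\pm D$ for some $k\ge2$. So it is zero.

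Therefore $\mathcal P$ is the planar algebra of $O_N$, $Sp_N$ or $U_N$. This gives a monoidal equivalence of the projective versions. It preserves dimensions, as both are of Kac type.
\end{proof}

\subsection{There are no further relations}\label{secc.last}

Let $K$ be the compact group from Proposition~\ref{P.tilde} and $\kk$ its complexified Lie algebra. We identify the representations of $K$ with those of $P\tilde G$. Note that $\kk$ is a summand of $V\otimes V$, so it is irreducible for $G$. The next lemma adapts Burnside's argument on norms of character values. The proposition after it is modelled on Larsen's alternative \cite{Kat04}.

\begin{lem}\label{L.infinite}
The quantum group $PG$ is infinite.
\end{lem}
\begin{proof}
Suppose that it is finite. The eigenvalues of $\chi:=\chi_{V\otimes V}$ on $L^2(PG)$ are non-negative algebraic integers with rational power sums. So the product of the non-zero ones is a positive integer. The law $\nu$ of $\chi$ under $h$ thus satisfies $\int_{t>0}\log t\,d\nu\ge0$.

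By \eqref{eq.agree}, the moments of $\nu$ converge to $(2k-1)!!$ or to $k!$. So $\nu$ converges to the law of a squared standard Gaussian or to the exponential law. Both are atomless and have $\int\log t<0$. Let $f$ be the continuous function that equals $\log t$ for $t\ge\varepsilon$ and is linear on $[0,\varepsilon]$ with $f(0)=0$. Then $\int f\,d\nu\ge0$. For small $\varepsilon$ these integrals have a negative limit, a contradiction.
\end{proof}

\begin{prop}\label{P.last}
Either $PG=P\tilde G$, or $K=PO_N$ and $PG$ is a twist of $PSO_N$.
\end{prop}
\begin{proof}
Here $N$ is fixed. Put $Y:=V\otimes V$. We show that the Casimir operator of $K$ commutes with all intertwiners of $PG$.

The moments of $\chi_Y$ for $PG$ dominate those for $K$, so $N^2$ lies in the support of its law. It is not an atom. Indeed, an eigenvector of the fusion matrix for $N^2$ in $\ell^2$ would be proportional to the dimension function, which is not square summable by Lemma~\ref{L.infinite}. So there are numbers $\varepsilon_i\searrow0$ and states $\omega_i$ on $\Pol PG$ under which $\chi_Y$ has the constant value $N^2-\varepsilon_i$. Averaging with the antipode, we may assume that all $(\id\otimes\omega_i)u_X$ are self-adjoint.

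On the characters of $K$, the state $\omega_i$ is given by a probability measure on $K$. It is supported on $\{\chi_Y=N^2-\varepsilon_i\}$, and these sets shrink to the identity. Since $\kk$ is simple, Taylor expansion gives $\varepsilon_i^{-1}(1-\omega_i(\chi_X)/d_X)\to\Omega_X$ for irreducible representations $X$ of $K$. Here $\Omega=-\sum_sa_s^2$ is a suitably normalized Casimir operator.

The positive operators $\varepsilon_i^{-1}\E(1-(\id\otimes\omega_i)u_X)$ thus have bounded trace. Along a subsequence, they converge to operators $\psi_X$. The family $\psi$ commutes with all intertwiners of $PG$, and $\tilde\E\psi=\Omega$, where $\tilde\E$ is the projection belonging to $\tilde G$. Consider the second difference
$$\Delta_X\psi:=\psi_{Y\otimes X\otimes Y}-\psi_{Y\otimes X}\otimes1-1\otimes\psi_{X\otimes Y}+1\otimes\psi_X\otimes1.$$
In leg notation, it is the limit of $-\varepsilon_i^{-1}\E(\id\otimes\omega_i)\big((u_1-1)u_2(u_3-1)\big)$. Insert an orthonormal basis of the GNS space before the last factor. This writes the expression as $-\E\sum_sT_s\otimes y_s$, with $T_s\in\Lin(Y\otimes X)$, $y_s\in\Lin(Y)$ and
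$$\sum_s\|y_s\|^2\to\alpha:=2\Tr\Omega_Y,\qquad\sum_s\|T_s\|^2\to\alpha\,d_X.$$

For a $\tilde G$-invariant projection $P$ on $\Lin(Y)$, the limit of $\sum_s\|Py_s\|^2$ is the pairing of $-\Delta_\C\psi$ with a rotation of $P$. So it depends only on $\Omega$ and can be computed in the category of $K$. There $\Delta_X\Omega=-2\sum_sa_s\otimes1\otimes a_s$. Hence the limit vanishes if $P$ is complementary to the copy of $\kk$ in $\Lin(Y)$ given by the Lie algebra action. Lemma~\ref{L.iso} now yields
$$\|\Delta_X\psi\|\le\alpha\sqrt{d_X/\dim\kk}=\|\Delta_X\Omega\|.$$
But $\Delta_X\Omega$ is the orthogonal projection $\tilde\E\Delta_X\psi$. So $\Delta_X\psi=\Delta_X\Omega$. We also have $\psi_\C=0$, and $\psi_Y=\Omega_Y$ by \eqref{eq.agree}. By induction, $\psi=\Omega$ on all tensor powers of $Y$.

It follows that $\Omega$ kills every $PG$-invariant vector. So an irreducible representation of $K$ with such a vector is trivial on the identity component. Unless $K=PO_N$ with $N$ even, this means $PG=P\tilde G$. In the remaining case, the only other possibility is that the determinant becomes trivial. Its half-braiding is unique, as $K$ has trivial centre, so the resulting category is that of $PSO_N$.
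\end{proof}

\section{Conclusion}

\begin{proof}[Proof of Theorem~\ref{T.main}]
By Lemma~\ref{L.Cr}, Proposition~\ref{P.square} applies. If $B\ne0$, Lemmata \ref{L.alg} and~\ref{L.VB} realize $G$ as a subgroup of $\Aut^+(A)$ with $\dim A=N+1$. Propositions \ref{P.freeperm} and~\ref{P.sym} then give (1) or (2). If $B=0$, either (3) holds, or Propositions \ref{P.tilde} and~\ref{P.last} give (4).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C.max}]
If $S_N\subsetneq G\subset S_N^+$, then the crossing is not an intertwiner of $G$. So $B_2$ is irreducible, and Proposition~\ref{P.freeperm} gives $G=S_N^+$.

If $O_N^*\subsetneq G\subsetneq O_N^+$, then $V_3$ is irreducible, so $4\le\ell\le20$. The proof of Proposition~\ref{P.first} uses generation by reflections only at the end of Case~A. It therefore produces a non-trivial one-dimensional $Z\subset V^{\otimes6}$. Since $PO_N^*=PU_N$ \cite{BV10} has no non-trivial characters, $Z$ is spanned by the uncappable invariant tensor of $O_N^*$. This tensor is a traceless operator on $V_3$ with eigenspaces of the different dimensions $N^2(N\pm1)/2-N$. So it is not a multiple of a unitary. But the marginal of $Z$ on the irreducible $V_3$ is scalar, a contradiction.
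\end{proof}

\begin{rem}[On the scope of the result]
The argument gives no explicit value of $N_0$. Some threshold is necessary, as the Weyl group of $E_8$ shows. We do not determine which cocycles occur in Theorem~\ref{T.main}. Nor do we classify the monomial quantum groups, which include the uncountable families of \cite{RW16,Maa20}.
\end{rem}

\end{document}
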